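\documentclass[oneside,english]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[unicode=true,pdfborder={0 0 0}]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\aaa}{\mathtt{aa}}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Ult}{Ult}
\DeclareMathOperator{\Hl}{Hull}
\DeclareMathOperator{\tp}{tp}
\newcommand\zfc{\mathrm{ZFC}}
\newcommand\zf{\mathrm{ZF}}
\newcommand\ord{\mathrm{Ord}}
\newcommand\hod{\mathrm{HOD}}
\newcommand\LL{\mathcal{L}}
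\newcommand\s{\mathfrak{S}}
\newcommand\T{\mathfrak{T}}
\newcommand\con{\subseteq}
\newcommand\pistol{0^{\P}}
\newcommand{\fin}[1]{[#1]^{<\omega}}

\begin{document}

\title{THE STATIONARY LOGIC CONSTRUCTIBLE MODEL IS AN ITERATED MOUSE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify $C(\aaa)$, the inner model constructed from stationary logic,
in the presence of large cardinals. It is a class length iterate of a
countable mouse $N$, whose existence follows from a cardinal $\kappa$ that
is $(\kappa+\omega)$-strong. Every regular $\kappa\geq\omega_2$ is
$(\kappa+n)$-strong in $C(\aaa)$ for all finite $n$, no inner model of
$C(\aaa)$ has a $(\kappa+\omega)$-strong cardinal $\kappa$, and the
original and revised definitions of the model agree. We also prove in
$\zfc$ that Club Determinacy holds if and only if $N$ exists.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

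\subsection{Introduction}

Kennedy, Magidor and V\"a\"an\"anen \cite{KMV2} obtained the model $C(\aaa)$
by running G\"odel's construction with stationary logic in place of
first-order logic. In small universes the result is malleable. Ya'ar
\cite{Yaar} showed by forcing over $L$ that generic sets can be coded into
it, and that repeating the construction can produce a decreasing sequence of
any prescribed ordinal length.

Large cardinals change the picture. A proper class of Woodin cardinals, or
PFA, implies \emph{Club Determinacy}: a definable family of countable subsets
of a level of $C(\aaa)$ either contains or omits a club \cite{KMV2}. Under
these hypotheses the uncountable regular cardinals are measurable in
$C(\aaa)$, and $C(\aaa)$ satisfies CH \cite{KMV2}. Goldberg and Steel
\cite{GS} proved from large cardinals that it satisfies GCH, the Ultrapower
Axiom and $V=\hod$. The model can have cardinals far beyond a measurable
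\cite{GS}, but under large cardinals it has no inner model with a Woodin
cardinal (see \cite{MV}). These results leave the basic questions open. Is
$C(\aaa)$ a fine structural model? Which large cardinals does it have? How
strong is Club Determinacy? We answer all three.

Call an active mouse \emph{$\omega$-strong} if its height is its own
$\kappa^{+\omega}$, where $\kappa$ is the critical point of the top extender,
and it contains all of its bounded definable subsets. Let $N$ be the least
such mouse. It exists if some $\kappa$ is $(\kappa+\omega)$-strong, or if
$\pistol$ exists, and hence under each of the hypotheses above. We write
$C_o(\aaa)$ for the model given by the original definition, which is the one
used in \cite{Yaar}.

\begin{theorem}\label{thm:A}
Club Determinacy holds if and only if $N$ exists.
\end{theorem}

\begin{theorem}\label{thm:B}
Assume that $N$ exists. Then $C_o(\aaa)=C(\aaa)$, and this model is the
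weasel left behind by the canonical iteration of $N$ (Definition
\ref{def:canonical}). Moreover:
\begin{enumerate}
\item $C(\aaa)$ satisfies $V=K$, and its reals are the reals of $N$.
\item The measurable cardinals of $C(\aaa)$ are exactly its regular cardinals
that have uncountable cofinality in $V$.
\item Every regular $\kappa\geq\omega_2$ is $(\kappa+n)$-strong in $C(\aaa)$
for all $n<\omega$. No inner model of $C(\aaa)$ has a cardinal $\kappa$ that
is $(\kappa+\omega)$-strong.
\item The theory of $C(\aaa)$ is the same in all inner and outer models of
$\zfc$ that contain $N$.
\end{enumerate}
\end{theorem}

In particular $C_o(\aaa)$ satisfies the Axiom of Choice when $N$ exists.
Uncertainty on this point was the reason for revising the definition in
\cite{KMV2}.

The bound $\kappa^{+\omega}$ arises as follows. A countable substructure of
an iterated mouse reveals the critical points of the iteration, and the action
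of the iteration maps on their power sets. A few more quantifiers give the
action on the next power set. Thus stationary logic detects an extender that
defines a new subset of some $\kappa^{+n}$. But one formula passes through
only finitely many power sets, and it cannot tell the top extender of $N$ from
a shorter one. In section \ref{sec:mouse} we define the iteration and its
final model $M$. In section \ref{sec:upper} we eliminate the quantifier $\aaa$
over $M$, which gives $C(\aaa)\con M$ and Club Determinacy. In section
\ref{sec:lower} we prove the two converses.

Several ingredients have precedents. Recovering measures from club filters
goes back to Kunen \cite{Kunen}. Models defined from other logics were
analyzed through iterated mice in \cite{KMV1}, by Mitchell \cite{Mitchell} and
by Welch \cite{Welch}. The same threshold appears in the work of Gitik and
Mitchell \cite{GM} on identifying indiscernibles for extenders, and the use of
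types to make long extenders indistinguishable is in the spirit of Gitik's
hidden extenders \cite{Gitik}. The embedding $e$ in Theorem \ref{thm:elim}
plays the part of the $\aaa$-ultrapower of \cite{KMV2}.

\subsection{Stationary logic and its constructible models}

We work in $\zfc$, and $\cf$ without qualification is computed in $V$.
Stationary logic $\LL(\aaa)$ \cite{BKM} has variables for countable subsets of
a structure. The formula $\aaa s\,\varphi$ holds if the countable sets $s$
satisfying $\varphi$ include a club. A structure is \emph{club determined} if
it satisfies $\aaa s\,\varphi\lor\aaa s\,\neg\varphi$ for every
$\varphi\in\LL(\aaa)$, with any elements and countable subsets as parameters.

The model $C_o(\aaa)$ is defined like $L$, taking the $\LL(\aaa)$-definable
subsets at successor steps. The levels of $C(\aaa)$ carry, in addition, a
predicate for $\LL(\aaa)$-truth in the earlier levels \cite{KMV2}. Both are
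inner models of $\zf$. Club Determinacy says that the levels of $C(\aaa)$ are
club determined.

Clubs project and lift, so formulas can be relativized from a level to any
structure in that level. Hence Club Determinacy implies that every structure
in $C(\aaa)$ is club determined. Also, each of the two models $W$ is
\emph{$\aaa$-closed}: if $\mathfrak A\in W$, then the subsets of $\mathfrak A$
that are $\LL(\aaa)$-definable from its elements belong to $W$.

\subsection{Mice and the core model}

We use Jensen's mice with non-overlapping extenders \cite{Jensen}, as in
\cite[Chapter 8]{Zeman}, and assume their basic iteration theory. We write
$Q|\nu$ for the initial segment of height $\nu$ without its top extender; a
\emph{level} includes the top extender. In $Q|\gamma^{+l}$ the successor is
computed in $Q$. The extender $E_\nu$ with critical point $\kappa$ is an
amenable $(\kappa,\nu)$-extender over $Q|\nu$. It is \emph{total} if it
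measures all subsets of $\kappa$ in $Q$. An \emph{extender on $\kappa$} in $Q$
always means a total extender of the sequence, and $\kappa$ is
\emph{measurable} in $Q$ if there is one. For such an $E_\nu$ we use these
properties.
\begin{enumerate}[label=(M\arabic*)]
\item $\Ult(Q,E_\nu)|\nu=Q|\nu$, and the extenders on $\kappa$ in the
ultrapower are those of $Q$ with index below $\nu$. The first extender on
$\kappa$ is equivalent to a normal measure.
\item No cardinal in $(\kappa,\nu]$ is measurable in $Q$ or in the ultrapower.
Every cardinal of $Q|\nu$ above $\kappa$ indexes an extender on $\kappa$.
\end{enumerate}
Normal iterations are linear, and iterability is absolute to inner models. A
\emph{weasel} is a proper class mouse. A set-sized mouse \emph{iterates past}
a weasel if their coiteration has length $\ord$.

\begin{fact}[{\cite{Jensen}; see \cite[Chapters 7--8]{Zeman},
\cite[\S1]{GM}, \cite[\S8]{Schindler}}]\label{fact:K}
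Assume that $\pistol$, the sharp for a strong cardinal, does not exist.
\begin{enumerate}
\item The core model $K$ is a weasel and is unchanged by set forcing. For an
uncountable limit cardinal $\lambda$, the segment $K|\lambda$ is the same in
all inner models including $H(\lambda)$.
\item If no mouse iterates past a weasel, then that weasel is a normal iterate
of $K$ without drops. Every elementary embedding of $K$ into a transitive
class is the map of such an iteration.
\item $(\lambda^+)^K=\lambda^+$ for every singular cardinal $\lambda$.
\end{enumerate}
\end{fact}

A mouse satisfying $\zfc+{}$``$\pistol$ does not exist'' satisfies $V=K$.
Indeed it is universal in itself, and the first extender of a nontrivial
iteration of its $K$ would not belong to the last model.

For a normal iteration $\langle S_\xi,i_{\xi\eta}\rangle$ we denote the
extender used at stage $\xi$ by $D_\xi$, its critical point by $\kappa_\xi$
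and its index by $\nu_\xi$. Put $\delta_\beta=\sup_{\xi<\beta}\nu_\xi$. By
convention iteration maps send top extenders to top extenders.

\begin{definition}
A total extender $D$ of $S_\beta$ is \emph{recurrent at $\beta$} if
$\cf(\beta)>\omega$ and $D=i_{\xi\beta}(D_\xi)$ for unboundedly many
$\xi<\beta$.
\end{definition}

In this case $\crit(D)=\delta_\beta=i_{\xi\beta}(\kappa_\xi)$ for club many
$\xi<\beta$. Also $D$ is countably complete in $V$, so ultrapowers by it are
well-founded. To see this, given $B_n\in D_{a_n}$ for $n<\omega$, choose $\xi$
as in the definition with all $a_n,B_n$ in the range of $i_{\xi\beta}$. Then
$i_{\xi\beta}^{-1}(a_n)\in B_n$ for every $n$.

\subsection{Hulls}

For a subset $s$ of a premouse $R$ let
\[
\Hl(s,\gamma)=\{f(a)\mid f\in s,\ a\in\fin\gamma\cap\dom(f)\}.
\]
We use this when $s\prec R$ and either $R\vDash\zfc$ and
$\gamma\leq\sup(s\cap\ord)$, or $R=Q|\mu^{+L}$ with $\mu$ inaccessible in $Q$,
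$1\leq L\leq\omega$ and $\gamma\leq\mu$. In these cases
$\Hl(s,\gamma)\prec R$. In the second case put $R_l=Q|\mu^{+l}$, and call
$s\prec R$ \emph{cofinal} if for every finite $l$ with $1\leq l\leq L$, each
element of $R_l$ belongs to an element of $s\cap R_l$. If all these
$(\mu^{+l})^Q$ have cofinality $\omega$ and $R\in X\prec H(\chi)$, then
$X\cap R$ is cofinal.

\begin{lemma}\label{lem:hull}
\begin{enumerate}
\item If $Q=\Hl(s,\delta)$ for a countable $s\con Q$, then every regular
cardinal of $Q$ above $\delta$ has cofinality $\omega$.
\item Let $R=Q|\mu^{+L}$ and let $s\prec R$ be cofinal. If $s\con Z\prec R$
and $Z\cap\mu$ is an ordinal $\gamma\leq\mu$, then $Z=\Hl(s,\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each $f\in s$ contributes a bounded subset of the cardinal.

(2) We show $Z\cap R_l\con\Hl(s,\gamma)$ by induction on $l$. For $l=0$ use a
bijection $\mu\to R_0$ in $s$. If $x\in Z\cap R_{l+1}$, then $x$ is in the
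range of some $h\in s$ with domain $R_l$. So $x=h(y)$ for some
$y\in Z\cap R_l$.
\end{proof}

\section{The mouse and its canonical iteration}\label{sec:mouse}

\subsection{Extender structures}

\begin{definition}
Let $j$ be an elementary embedding of $Q|\gamma^+$ into a transitive model,
with critical point $\gamma$, such that $j(Q|\gamma)|\gamma^+=Q|\gamma^+$. Its
\emph{extender structure} is $\s(j)=(U,G)$, where
\[
U=j(Q|\gamma)|\gamma^{+\omega},\qquad
G=\{\langle x,B\rangle\mid B\in Q,\ B\con Q|\gamma,\ x\in U\cap j(B)\}.
\]
For the ultrapower map $j_D$ of an extender $D$ we write
$\s(D)=(U(D),G(D))$. Put $U_r=U|\gamma^{+r}$. A relation $B$ on $U$ is
\emph{amenable} if $B\cap U_r\in U$ for every $r$. The structure is
\emph{$\omega$-strong} if all relations definable over it are amenable.
\end{definition}

We regard $G$ as an extender whose generators are the elements of $U$.

\begin{lemma}\label{lem:subext}
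Let $\s=(U,G)$ be an extender structure, $m\geq1$, and $\vec B$ a finite list
of amenable relations that includes $G$. For $r>m$ let $X_r$ consist of the
elements definable in $(U_r,\vec B)$ from parameters in $U_m$. Let
$X=\bigcup_rX_r$ and
\[
A=\{\langle r,\varphi,x\rangle\mid r>m,\ x\in U_m,\
(U_r,\vec B)\vDash\varphi(x)\}.
\]
Then $X_r\in X_{r+1}$ and $X\prec_{\Sigma_1}(U,\vec B)$. The transitive
collapse $\bar\s=(\bar U,\bar G)$ of $(X,G)$ is an extender structure with
$\bar U_m=U_m$, and its ultrapowers embed into those by $G$. Both $\bar\s$ and
the sequence of the collapsed $X_r$ are computed absolutely from $A$ and
$U_m$.
\end{lemma}

\begin{proof}
The structure $(U_r,\vec B)$ is a definable element of $(U_{r+1},\vec B)$.
Hence $X_r\in X_{r+1}$ and $X_r\con X_{r+1}$, which gives
$\Sigma_1$-elementarity. For $f\in U_1$ the relation $y=j(f)(x)$ on $U$ is
expressed by $G$. So the elementary substructure $\{j(f)(x)\mid x\in X\}$ of
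the ultrapower meets $U$ exactly in $X$, and its collapse is the ultrapower by
$\bar G$. Finally, $A$ gives the diagrams of the $X_r$ and the inclusions
between them.
\end{proof}

\subsection{$\omega$-strong mice}

\begin{definition}
An active mouse $Q$ whose top extender has critical point $\kappa$ is
\emph{$\omega$-strong} if its height is $\sup_n(\kappa^{+n})^Q$ and every
bounded subset definable over $Q$ belongs to $Q$. A mouse is \emph{small} if
none of its levels, itself included, is $\omega$-strong. An $\omega$-strong
mouse is \emph{minimal} if its proper levels are small.
\end{definition}

\begin{lemma}\label{lem:small}
\begin{enumerate}
\item If $D$ is the top extender of a small mouse, then its index is at most
the height of $U(D)$, and $\s(D)$ is not $\omega$-strong.
\item The ultrapower of an $\omega$-strong mouse by a total extender uses only
functions in the mouse, and its map is fully elementary.
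\item Any two minimal $\omega$-strong mice are elementarily equivalent.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\nu$ be the index and $\lambda$ the height of $U(D)$. If
$\lambda<\nu$, the level of height $\lambda$ is $\omega$-strong by (M2). If
$\lambda=\nu$, the mouse and $\s(D)$ have the same definable relations. If
$\nu<\lambda$, then $G(D)$ is not amenable, since $D$ does not belong to its
own ultrapower.

(2) Let $f$ be a definable function on $[\mu]^k$, where $\mu$ is the critical
point. The partition of $[\mu]^k$ according to the least $r$ with
$f(u)\in Q|\kappa^{+r}$ belongs to $Q$, and so does the restriction of $f$ to
each piece. Every component ultrafilter contains a piece. So \L o\'s's theorem
holds for all formulas.

(3) Iterates of small mice are small: iteration preserves smallness of the
proper levels, having a largest cardinal, and having a projectum below the
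height. Compare the two mice. One side does not drop and its last model, which
is $\omega$-strong by (2), is a level of the other last model. So the other
side does not drop either, and by minimality the last models are equal.
\end{proof}

Thus, if there is an $\omega$-strong mouse, there is a unique pointwise
definable minimal one. This is $N$. By diagonalization its theory is not an
element of $N$.

\begin{proposition}\label{prop:exists}
If $\pistol$ exists, or some $\kappa$ is $(\kappa+\omega)$-strong, then $N$
exists.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:small}(1), $\pistol$ is not small. Suppose it does not
exist, and let $j:V\to V'$ have critical point $\kappa$ with
$V_{\kappa+\omega}\con V'$. By Fact \ref{fact:K}, $K$ and $j(K)$ agree below
$\kappa^{+\omega}$, and $j$ restricts to an iteration map of $K$. Its first
extender is on $\kappa$ and has index at least $\kappa^{+\omega}$. So $K$ is
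not small.
\end{proof}

\subsection{The canonical iteration}

Until section \ref{sec:lower} we assume that $N$ exists. Let $F$ be its top
extender and $\kappa=\crit(F)$. The idea is to apply each extender until it
becomes recurrent. Some extenders must be skipped, because they would leave
behind successor cardinals of uncountable cofinality.

\begin{definition}
An extender $D$ on $\mu$ in $Q$ is \emph{good} if there is no $l\geq1$ for
which the $Q$-cofinality of $(\mu^{+l})^{U(D)}$ is measurable in $Q$.
\end{definition}

The first extender on $\mu$ is good, since these cofinalities all equal
$(\mu^+)^Q$. The extender $F$ is good as well.

\begin{definition}\label{def:canonical}
The \emph{canonical iteration} $\langle N_\alpha,i_{\alpha\beta}\rangle$ of
$N$ has length $\ord$. The extender $D_\alpha$ is the first good extender of
$N_\alpha$ that has critical point at least $\delta_\alpha$ and is not
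recurrent at $\alpha$. If there is none, $D_\alpha$ is the top extender
$F_\alpha$. Let $M=\bigcup_\alpha N_\alpha|\kappa_\alpha$.

A stage $\alpha$ is \emph{initial} if $D_\alpha$ is the first extender on
$\kappa_\alpha$, a \emph{top stage} if $\kappa_\alpha=\crit(F_\alpha)$, and an
\emph{$F$-stage} if $D_\alpha=F_\alpha$.
\end{definition}

Note that $M|\kappa_\alpha^{+\omega}=U(D_\alpha)$ and
$N_\alpha=\Hl(\ran(i_{0\alpha}),\delta_\alpha)$. A stage $\alpha$ is initial
unless $\cf(\alpha)>\omega$ and $i_{\xi\alpha}(\kappa_\xi)=\kappa_\alpha$ for
unboundedly many $\xi<\alpha$. We also have:
\begin{enumerate}[label=(R)]
\item If $D=D_\beta$, or $D$ is recurrent at $\beta$, then every earlier good
extender on $\crit(D)$ is recurrent at $\beta$.
\end{enumerate}
The first case is the rule itself. For the second, apply the first at the
stages where preimages of $D$ were used.

\begin{lemma}\label{lem:Fstages}
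A limit of $F$-stages that has uncountable cofinality is an $F$-stage. Every
regular $\vartheta\geq\omega_2$ is an $F$-stage, and
$\kappa_\vartheta=\vartheta$.
\end{lemma}

\begin{proof}
The first assertion follows from (R). The models before $\vartheta$ have size
below $\vartheta$. By Fodor's lemma there is a stationary $T\con\vartheta$ of
points of cofinality $\omega_1$ with $i_{\alpha\beta}(D_\alpha)=D_\beta$ for
$\alpha<\beta$ in $T$. If $\beta\in T$ is a limit point of $T$, then $D_\beta$
is recurrent at $\beta$, so $\beta$ is an $F$-stage. Hence $\vartheta$ is a
limit of $F$-stages, and $\kappa_\vartheta=\delta_\vartheta=\vartheta$.
\end{proof}

So $M$ is a weasel, and it is the direct limit of the elementary system of the
models $N_\alpha|\crit(F_\alpha)$. It has the same reals as $N$. By Lemma
\ref{lem:small}(3) it therefore contains no $\omega$-strong mouse. It follows
that $M$ and $N|\kappa$ satisfy ``$\pistol$ does not exist and $V=K$''.

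\begin{lemma}\label{lem:cof}
Let $\mu$ be an uncountable regular cardinal of $M$. If $\mu$ is not
measurable in $M$, then $\cf(\mu)=\omega$. If it is measurable, then
$\mu=\delta_\beta$ for some $\beta$ of uncountable cofinality, and every
extender on $\mu$ in $M$ that is good in $N_\beta$ is recurrent at $\beta$.
\end{lemma}

\begin{proof}
We use induction on $\mu$. Let $\beta$ be least with $\kappa_\beta\geq\mu$.

Suppose first that $\beta=\xi+1$ and $\mu\leq\nu_\xi$. Then $\mu$ is a
successor cardinal of $U(D_\xi)$. Its $N_\xi$-cofinality $\tau$ is not
measurable in $N_\xi$, so $\tau\neq\kappa_\xi$. We get $\cf(\tau)=\omega$ by
induction if $\tau<\kappa_\xi$, and by Lemma \ref{lem:hull}(1) if
$\tau>\kappa_\xi$.

Otherwise $\mu$ is regular in $N_\beta$, and either $\delta_\beta<\mu$, or
$\beta$ is a limit and $\delta_\beta=\mu$. Suppose that $\cf(\beta)>\omega$
and $i_{\xi\beta}(\kappa_\xi)=\mu$ for unboundedly many $\xi<\beta$. These
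$\xi$ form a club, whose points of cofinality $\omega$ are initial. So the
first extender on $\mu$ is recurrent at $\beta$, and $\mu$ is measurable in
$M$. The good extenders on $\mu$ that remain in $M$ were passed over at stage
$\beta$, so they are recurrent.

In the remaining case no extender on $\mu$ is recurrent at $\beta$. If there
is an extender on $\mu$, the first one is used. Thus $\mu$ is not measurable
in $M$. If $\delta_\beta<\mu$ or $\cf(\beta)=\omega$, then $\cf(\mu)=\omega$.
If neither holds, then for all large $\xi<\beta$ the preimage of $\mu$ in
$N_\xi$ is a regular cardinal above $\kappa_\xi$. It has cofinality $\omega$,
and $i_{\xi\beta}$ is continuous at it.
\end{proof}

The least measurable cardinal of $M$ is $\omega_1$. If $\alpha$ is initial, a
regular cardinal of $N_\alpha$ has uncountable cofinality exactly when it is
measurable and below $\kappa_\alpha$.

\section{Eliminating the stationary quantifier}\label{sec:upper}

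We will show that the inclusion of a typical countable substructure in a level
of $M$ is indistinguishable from an iteration that the substructure defines
itself.

\subsection{Types of embeddings}

In this section mice are models of $\zfc$ or iterates of $N$. An elementary
$j:P\to Q$ with critical point $\gamma$ is an \emph{extender embedding} if
every element of $Q$ has the form $j(f)(d)$ with $d\in j(P|\gamma)$.

\begin{definition}
For a finite sequence $c$ from $j(P|\gamma)$ let
\begin{align*}
\tp^j_0(c)&=\{B\in P\mid B\con P|\gamma,\ c\in j(B)\},\\
\tp^j_{n+1}(c)&=\{\tp^j_n(c^\frown d)\mid d\in j(P|\gamma)\}.
\end{align*}
Put $\tp_n(j)=\tp^j_n(\varnothing)$.
\end{definition}

These types depend only on the action of $j$ on subsets of $P|\gamma$. They
need not belong to $P$. When $\tp_n^j(c)$ does, it lies in $P|\gamma^{+n+2}$,
and the lower types of $c$ are definable from it.

Suppose $Q$ and $Q'$ come with elementary embeddings from a common base model.
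For finite tuples $a,a'$, write $(Q,a)\equiv_0(Q',a')$ if they satisfy the
same first-order formulas with parameters from the base. Write
$(Q,a)\equiv_{m+1}(Q',a')$ if for every $b\in Q$ there is $b'\in Q'$ with
$(Q,a,b)\equiv_m(Q',a',b')$, and conversely. These relations are preserved by
deleting entries and by adding definable ones. If the embeddings $j,j'$ from
the base are extender embeddings with the same critical point, then
$(Q,c)\equiv_n(Q',c')$ implies $\tp^j_n(c)=\tp^{j'}_n(c')$.

\begin{lemma}\label{lem:step}
Let $j:P\to Q$ and $j':P'\to Q'$ be extender embeddings with critical points
$\gamma,\gamma'$, where $P,P'$ have a common base. Suppose that
$u=\tp_n^j(c)\in P$, $u'=\tp_n^{j'}(c')\in P'$ and $m\leq n$. Then
\[
(P,a,\gamma,u)\equiv_m(P',a',\gamma',u')\quad\text{implies}\quad
(Q,j(a),c)\equiv_m(Q',j'(a'),c').
\]
\end{lemma}

\begin{proof}
We may assume $m=n$, and use induction. For $n=0$, note that
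$Q\vDash\varphi(j(a),c)$ iff
$\{x\in P|\gamma\mid P\vDash\varphi(a,x)\}\in u$. For $n+1$, let
$b=j(f)(d)\in Q$ and $v=\tp^j_n(c^\frown d)\in u$. Choose $f',v'$ with
\[
(P,a,\gamma,u,f,v)\equiv_n(P',a',\gamma',u',f',v').
\]
Then $v'\in u'$, so $v'=\tp_n^{j'}(c'^\frown d')$ for some $d'$. By induction
$b'=j'(f')(d')$ answers $b$. The other direction is symmetric.
\end{proof}

Say that a pair of maps $(j,j')$ \emph{preserves $\equiv_m$} if
$(P,a)\equiv_m(P',a')$ always implies $(Q,j(a))\equiv_m(Q',j'(a'))$.

\begin{lemma}\label{lem:limit}
Consider two elementary direct systems of length $\omega$ over a common base.
If each pair of corresponding steps preserves $\equiv_m$ for all $m\leq n$,
then so does each pair of maps into the direct limits.
\end{lemma}

\begin{proof}
Use induction on $m$. An element of one limit comes from a finite stage.
Answer it at that stage, and apply the case $m-1$.
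\end{proof}

\subsection{Blocks and sweeps}

\begin{definition}
Let $Q\vDash\zfc$ be a small mouse with at least two measurable cardinals, and
let $\gamma$ be measurable in $Q$. We define inside $Q$ an iteration, the
\emph{block at $\gamma$}, with map $b_\gamma$.

If $\gamma$ is the least measurable, iterate its measure $\mu_1$ times, where
$\mu_1$ is the second measurable. Otherwise start with the first extender on
$\gamma$ and follow the rule of Definition \ref{def:canonical}, with one
change. In the definition of recurrence, ``$\cf(\beta)>\omega$'' is replaced
by ``$\cf^Q(\beta)$ is measurable in $Q$ and below $\gamma$''. Stop as soon as
all good extenders on the image of $\gamma$ are recurrent.

Put $t_n(\gamma)^Q=\tp_n(b_\gamma)$. In $N_\alpha$ we compute $t_n(\gamma)$
inside $N_\alpha|\crit(F_\alpha)$.
\end{definition}

The block ends. Otherwise the argument of Lemma \ref{lem:Fstages}, run in $Q$
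at a large regular cardinal, would give a stage at which a recurrent extender
is used. So $b_\gamma$ is an extender embedding, and $t_n$ is a definable
function of $Q$.

\begin{lemma}\label{lem:block}
Let $\alpha$ be initial, with $\gamma=\kappa_\alpha>\omega_1$. Assume one of
the following.
\begin{enumerate}[label=(\roman*)]
\item $\alpha$ is not a top stage, $R=N_\alpha|\gamma^{+\omega}$, and $\beta$
is the first later stage at which all good extenders on
$i_{\alpha\beta}(\gamma)$ are recurrent.
\item $E$ is a good extender on $\gamma$ in $N_\alpha$ other than the first,
$R=U(E)$, and $\beta$ is the first later stage with
$D_\beta=i_{\alpha\beta}(E)$.
\end{enumerate}
Let $Q\vDash\zfc$ be a small mouse with $Q|\gamma^{+\omega}=R$, whose regular
cardinals $\geq\gamma$ all have cofinality $\omega$. Then $b_\gamma^Q$ and
$i_{\alpha\beta}$ agree on $R$. Hence $\tp_n(i_{\alpha\beta})=t_n(\gamma)^Q$
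for every $n$.
\end{lemma}

The assumptions on $Q$ hold for $N_\alpha|\crit(F_\alpha)$ in case (i). They
hold for $\Ult(N_\alpha,E)|j_E(\gamma)$ in case (ii), by goodness and Lemma
\ref{lem:hull}(1).

\begin{proof}
Let $D$ be a total extender of $R$, with critical point $\mu\leq\gamma$. We
claim that every $f:[\mu]^{|a|}\to R$ in $N_\alpha$ agrees $D_a$-almost
everywhere with a function in $R$. By countable completeness, and using the
well-order of $R$, we may assume that $f$ maps into $(\gamma^{+l})^R$. If
$l=0$, then $f\in R$. If $l>0$, the $N_\alpha$-cofinality of $(\gamma^{+l})^R$
is not $\mu$. So $f$ is bounded almost everywhere, and an injection in $R$
reduces the claim to the case $l-1$. Therefore the ultrapower of $N_\alpha$ by
$D$ restricts to the ultrapower of $R$ by $D$.

Also, $D$ is good in $N_\alpha$ iff it is good in $R$. Indeed, an ordinal of
$R$-cofinality at most $\gamma$ has the same cofinality in $N_\alpha$, and an
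ordinal of larger $R$-cofinality has non-measurable cofinality in both models.
Both observations hold for $Q$ in place of $N_\alpha$, and they pass to
iterates by elementarity.

By Lemma \ref{lem:cof} and the assumption on $Q$, a limit ordinal $\zeta\in Q$
has uncountable cofinality iff $\cf^Q(\zeta)$ is measurable and below
$\gamma$. So the two notions of recurrence agree. By induction on $\zeta$,
stage $\zeta$ of the block and stage $\alpha+\zeta$ of the canonical iteration
have the same image of $R$, and they use the same extender until the block
ends.

In case (i) it ends at $\beta$ by definition. In case (ii) the image of $E$ is
not used before the block ends, by (R). When the block ends, this image is
therefore the first good extender on the image of $\gamma$ that is not
recurrent, and it is used.
\end{proof}

\begin{definition}
A \emph{sweep} is a continuous direct system
$\langle Q_\xi,j_{\xi\eta}\mid\xi\leq\eta\leq\rho\rangle$ of mice, together
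with a continuous sequence of ordinals $\sigma_\xi$, such that for $\xi<\rho$:
\begin{enumerate}
\item $j_{\xi,\xi+1}$ is an extender embedding whose critical point
$\gamma_\xi$ is the least measurable of $Q_\xi$ that is $\geq\sigma_\xi$;
\item $\tp_n(j_{\xi,\xi+1})=t_n(\gamma_\xi)^{Q_\xi}$ for every $n$;
\item $\sigma_{\xi+1}=j_{\xi,\xi+1}(\gamma_\xi)+1$.
\end{enumerate}
It runs \emph{from $\sigma_0$ to $\zeta$} if $\rho$ is the first $\xi$ for
which $Q_\xi$ has no measurable in $[\sigma_\xi,j_{0\xi}(\zeta))$. We allow
$\zeta=\ord$.
\end{definition}

For example, let $\xi$ be a top stage and $\alpha$ the next one. Cut the
canonical iteration from $\xi+1$ to $\alpha$ into segments as in Lemma
\ref{lem:block}(i). At a limit of such segments nothing is recurrent, so the
next stage is again initial. Thus we get a sweep from $\kappa_\xi+1$ to
$\crit(F_{\xi+1})$.

In any sweep, if $\gamma\in[\sigma_\tau,j_{0\tau}(\zeta))$ is measurable in
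$Q_\tau$, then $\gamma_\eta=j_{\tau\eta}(\gamma)$ for exactly one
$\eta\in[\tau,\rho)$. The part between $\tau$ and $\eta$ is a sweep from
$\sigma_\tau$ to $\gamma$.

\begin{lemma}\label{lem:sweep}
Consider a sweep from $\sigma$ to $\zeta$ and a sweep from $\sigma'$ to
$\zeta'$, over a common base. If
$(Q_0,a,\sigma,\zeta)\equiv_m(Q_0',a',\sigma',\zeta')$, then
$(Q_\rho,j_{0\rho}(a))\equiv_m(Q'_{\rho'},j'_{0\rho'}(a'))$.
\end{lemma}

\begin{proof}
The case $m=0$ is elementarity. Assume the lemma for $m$, and its hypothesis
for $m+1$. We suppress the embeddings and include $\zeta,\zeta'$ in $a,a'$.

\begin{claim}
If $\tau\leq\rho$ is zero or a successor and $b\in Q_\tau$, then there are
$\tau'\leq\rho'$ and $b'$ with
$(Q_\tau,a,\sigma_\tau,b)\equiv_m(Q'_{\tau'},a',\sigma'_{\tau'},b')$.
\end{claim}

\begin{proof}
We use induction on $\tau$. The case $\tau=0$ is the hypothesis. Let
$\tau=\eta+1$ and $b=j_{\eta\tau}(f)(d)$. The type
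$u=\tp_m^{j_{\eta\tau}}(d)$ belongs to $t_{m+1}(\gamma_\eta)$, hence to
$Q_\eta$. The triple $(f,u,\gamma_\eta)$ has a preimage
$(\bar f,\bar u,\bar\gamma)$ at some stage $\bar\tau\leq\eta$ that is zero or
a successor. The claim for $\bar\tau$ gives an answer
$(\bar f',\bar u',\bar\gamma')$. Apply the lemma for $m$ to the parts of the
two sweeps that run on to $\bar\gamma$ and to $\bar\gamma'$. This gives
$\eta'<\rho'$ with
\[
(Q_\eta,a,f,u,\gamma_\eta)\equiv_m(Q'_{\eta'},a',f',u',\gamma'_{\eta'}).
\]
So $u'\in t_{m+1}(\gamma'_{\eta'})$, and $u'$ is the type of some $d'$ in the
next step. Lemma \ref{lem:step} gives the claim with $\tau'=\eta'+1$.
\end{proof}

Every element of $Q_\rho$ comes from a stage as in the claim. Answer it there,
and apply the lemma for $m$ to the remaining parts of the sweeps. The other
direction is symmetric.
\end{proof}

\subsection{Hiding the top extender}

At some stages $F$ is used even though it is recurrent. We now show that types
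cannot detect this. It is here that the strength of $N$ is needed. For an
extender $E$ on $\kappa$ other than the first, let $t_n^E$ denote
$t_n(\kappa)$ as computed in $\Ult(N,E)|j_E(\kappa)$.

\begin{lemma}\label{lem:reflect}
For every $n$ there is a good extender $E\neq F$ on $\kappa$ in $N$, other
than the first, such that $t_n^E=t_n^F$ and
$\tp_n^{j_E}(\kappa)=\tp_n^{j_F}(\kappa)$.
\end{lemma}

\begin{proof}
Let $j=j_F$ and $\s(F)=(U,G)$, so that $U$ is the universe of $N$. For
$f\in U_1$ and $x\in U$ let $\tau_l(f,x)=\tp_l^j(j(f)(x))$, whenever this
makes sense. By induction on $l$, the function $\tau_l$ is definable over $N$.
Its values are bounded definable sets, so they belong to $U_{l+2}$.

Apply Lemma \ref{lem:subext} to $G,\tau_0,\dots,\tau_n$ with $m=n+3$. The set
$A$ is bounded and definable, so $A$ and $\bar G$ belong to $N$. Let
$\bar\jmath$ be the ultrapower map of $\bar G$, and $h$ the factor map into
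$\Ult(N,F)$. The hull $X$ is $\Sigma_1$-elementary and contains all values of
the $\tau_l$. So by induction on $l\leq n$,
\[
\tp_l^{\bar\jmath}(c)=\tp_l^j(h(c)).
\]
Also $h$ is the identity on $U_m$, so it fixes $\kappa$ and $t_n(\kappa)$.
Thus $\bar\jmath$ satisfies the two equations.

The model $\Ult(N,F)|j(\kappa)$ contains $\bar G$ and satisfies $V=K$. Its
ultrapower by $\bar G$ is well-founded, since a failure would be witnessed by
functions in $U_1$. By Fact \ref{fact:K}(2) the ultrapower map is an iteration
map. A second critical point of this iteration would be an inaccessible
generator above $\kappa$, and $\bar G$ has none. So $\bar G$ is equivalent to
one extender $E$ on $\kappa$, which precedes $F$ by (M1). It is not the first,
since its ultrapower includes $U_3$.

For $1\leq l\leq m$ the ordinal $(\kappa^{+l})^{\bar U}$ is a successor
cardinal of $N$. For $l>m$ the ordinals $\sup(X_r\cap\kappa^{+l})$, $r>l$,
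increase strictly, because $X_r\in X_{r+1}$. So $(\kappa^{+l})^{\bar U}$ has
cofinality $\omega$ in $N$. Hence $E$ is good.
\end{proof}

\begin{theorem}\label{thm:hide}
If $\alpha$ is an initial top stage and $\beta>\alpha$ is an $F$-stage, then
$\tp_n(i_{\alpha\beta})=i_{0\alpha}(t_n^F)$ for every $n$.
\end{theorem}

\begin{proof}
Let $\beta_0$ be the first $F$-stage after $\alpha$. For $\beta=\beta_0$ the
theorem is Lemma \ref{lem:block}(ii). In general we use induction on $n$, the
case $n=0$ being trivial. Assume the theorem for $n$.

\begin{claim}
Let $\beta<\beta'$ be $F$-stages above $\alpha$, and let $c$ be a finite
sequence from $M|\kappa_\beta$. Then $c$ has the same $n$-type under
$i_{\alpha\beta}$ and $i_{\alpha\beta'}$.
\end{claim}

\begin{proof}
By (R) there is an initial top stage $\xi\in[\alpha,\beta)$ with
$c\in M|\kappa_\xi$. The maps $i_{\xi\beta}$ and $i_{\xi\beta'}$ fix $c$ and
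have the same $n$-type, which lies in $N_\xi$. By Lemma \ref{lem:step},
$(N_\beta,c)\equiv_n(N_{\beta'},c)$ over $N_\alpha$.
\end{proof}

We prove the case $n+1$ by induction on $\beta$, for all $\alpha$ at once. If
$\beta$ is a limit of $F$-stages, then by the claim
$\tp_{n+1}(i_{\alpha\beta})$ is the union of the types
$\tp_{n+1}(i_{\alpha\xi})$ for $F$-stages $\xi\in(\alpha,\beta)$, and we are
done.

Otherwise, assume $\beta>\beta_0$, and let $\xi^*<\beta$ be the supremum of
the $F$-stages below $\beta$. If $\xi^*$ is an $F$-stage, let $\xi_0=\xi^*$.
If not, it has cofinality $\omega$ by Lemma \ref{lem:Fstages}, and we choose
$F$-stages $\alpha<\xi_0<\xi_1<\cdots$ cofinal in it. Put $\alpha_0=\alpha$,
and let $\alpha_{r+1}$ be the first top stage after $\xi_r$. Let
$\alpha_\infty$ be the supremum of the $\alpha_r$. All of these are initial
top stages, and $\beta$ is the first $F$-stage after $\alpha_\infty$.

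Take $E$ from Lemma \ref{lem:reflect} for $n+1$. We build a second sequence of
the same length. Put $\alpha_0'=\alpha$. Let $\xi_r'$ be the first stage after
$\alpha'_r$ at which the image of $E$ is used, let $\alpha'_{r+1}$ be the next
top stage, and let $\alpha'_\infty$ be the supremum. The image of $E$ is
recurrent at $\beta_0$, so $\alpha'_\infty<\beta_0$.

This factors $i_{\alpha\beta}$ and $i_{\alpha\beta_0}$ into corresponding
parts. Each pair of parts preserves $\equiv_m$ over $N_\alpha$ for
$m\leq n+1$:
\begin{itemize}
\item From $\alpha_r$ to $\xi_r$, and from $\alpha_r'$ to $\xi'_r$, the
$(n+1)$-types are the images of $t^F_{n+1}=t^E_{n+1}$. This holds by the
induction on $\beta$ and by Lemma \ref{lem:block}(ii), respectively. Apply
Lemma \ref{lem:step}.
\item At $\xi_r$ and $\xi'_r$ the images of $F$ and $E$ are used. Apply Lemma
\ref{lem:step}, with the critical points as $c,c'$. Then apply Lemma
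\ref{lem:sweep} to the sweeps leading to $\alpha_{r+1}$ and $\alpha'_{r+1}$.
\item From $\alpha_\infty$ to $\beta$, and from $\alpha'_\infty$ to $\beta_0$,
the $(n+1)$-types are the images of $t_{n+1}^F$ by Lemma \ref{lem:block}(ii).
\end{itemize}
Using Lemma \ref{lem:limit} if the sequences are infinite, we get
$N_\beta\equiv_{n+1}N_{\beta_0}$ over $N_\alpha$. Hence
$\tp_{n+1}(i_{\alpha\beta})=\tp_{n+1}(i_{\alpha\beta_0})$.
\end{proof}

\subsection{Countable substructures}

Call $P=M|\theta$ \emph{suitable} if in $M$ the cardinal $\theta$ is
inaccessible, not measurable, and above the second measurable. The suitable
segments form a definable class of $M$, and they exhaust $M$.

\begin{theorem}\label{thm:factor}
Let $P=M|\theta$ be suitable. Let $X\prec H(\chi)$ be countable and contain
$\theta$ and the canonical iteration up to a regular
$\vartheta>\max(\theta,\omega_1)$. Then the inverse $\pi:\bar P\to P$ of the
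collapse of $X\cap P$ is the map of a sweep from $0$ to $\ord$.
\end{theorem}

\begin{proof}
Write $Y(\rho)=\Hl(X\cap P,\rho)$. Since $\cf(\theta)=\omega$, the set $X$ is
cofinal in $\theta$. Put $\rho_0=0$. Let $\gamma_\xi$ be the least ordinal not
in $Y(\rho_\xi)$, and stop if $\gamma_\xi=\theta$. Otherwise let
$\rho_{\xi+1}=\mu_\xi$ be the least ordinal of $Y(\rho_\xi)$ above
$\gamma_\xi$. Take suprema at limits.

The collapses $Q_\xi$ of the $Y(\rho_\xi)$ form a continuous system from
$\bar P$ to $P$. Its steps $j_\xi$ are extender embeddings with critical point
$\gamma_\xi$, and $j_\xi(\gamma_\xi)=\mu_\xi$. By induction on $\xi$ we have:
\begin{equation}\label{eq:skip}
\begin{gathered}
\text{if $\varepsilon<\mu$, $Y(\varepsilon)\cap\mu=\varepsilon$, and
$\mu_\eta<\mu$ for all $\eta<\xi$,}\\
\text{then $\rho_\xi\leq\gamma_\xi\leq\varepsilon$.}
\end{gathered}
\end{equation}

\begin{claim}
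No measurable $\mu<\gamma_\xi$ of $M$ lies above all the $\mu_\eta$,
$\eta<\xi$.
\end{claim}

\begin{proof}
For $\rho<\mu$, the set $Y(\rho)\cap\mu$ is a countable union of bounded sets,
so it is bounded. Hence such a $\mu$ equals $\rho_\xi$, and $\xi$ is a limit.
Choose $\eta<\xi$ with $\mu\in Y(\rho_\eta)$, and let
$\varepsilon=\sup(Y(\rho_\eta)\cap\mu)<\mu$. Regularity of $\mu$ in $P$ gives
$Y(\varepsilon)\cap\mu=\varepsilon$, contradicting \eqref{eq:skip}.
\end{proof}

It remains to show that each $\gamma_\xi<\theta$ is measurable in $Q_\xi$ and
that $j_\xi$ has the right types. Fix $\xi$ and omit it from the notation.
Note that $Y(\rho)=Y(\gamma)$.

\begin{claim}
There is an initial stage $\alpha\notin X$ with $\gamma=\kappa_\alpha$. If
$\beta$ is the least ordinal of $X$ above $\alpha$, then
$\mu=i_{\alpha\beta}(\gamma)\leq\delta_\beta$.
\end{claim}

\begin{proof}
Let $\alpha$ be least with $\gamma<\nu_\alpha$. If $\gamma<\kappa_\alpha$,
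then $\gamma=i_{0\vartheta}(f)(a)$ for some $f\in N$ and $a\in\fin\gamma$. A
sufficient part of $i_{0\vartheta}(f)$ lies in $X\cap P$, so
$\gamma\in Y(\gamma)$, which is false. Thus $\kappa_\alpha\leq\gamma$. If
$\alpha\in X$, then Lemmas \ref{lem:cof} and \ref{lem:hull}(2) give
$M|\kappa_\alpha^{+\omega}\con Y(\kappa_\alpha)$, and again
$\gamma\in Y(\gamma)$. So $\alpha\notin X$.

Now $\cf(\beta)>\omega$, $\delta_\beta<\theta$, and
$\alpha_0=\sup(X\cap\beta)\leq\alpha$. For every $\eta\in[\alpha_0,\beta)$ we
have $X\cap N_\beta\con\ran(i_{\eta\beta})$, and
\begin{equation}\label{eq:range}
Y(\kappa_\eta)\cap\delta_\beta=\ran(i_{\eta\beta})\cap\delta_\beta.
\end{equation}
Indeed, $M$ and $N_\beta$ have the same functions
$\fin{\delta_\beta}\to\delta_\beta$, and each side of \eqref{eq:range}
consists of the values on $\fin{\kappa_\eta}$ of those functions that lie in
$X$. In particular $\kappa_\alpha\notin Y(\kappa_\alpha)$. The ordinal $\rho$
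is zero, a measurable of $M$, or a limit of measurables, so
$\rho\leq\kappa_\alpha$. Therefore $\gamma=\kappa_\alpha$. Since
$\delta_\beta\in X$, \eqref{eq:range} also gives
$\mu=i_{\alpha\beta}(\gamma)\leq\delta_\beta$.

If $\alpha$ were not initial, it would have uncountable cofinality, and
$i_{\eta\alpha}(\kappa_\eta)=\gamma$ for some $\eta\in[\alpha_0,\alpha)$. Then
$Y(\kappa_\eta)\cap\mu=\kappa_\eta<\gamma$, contradicting \eqref{eq:skip}.
\end{proof}

The cardinal $\mu$ is measurable in $M$. This follows from the agreement of
$M$ with $N_\beta$ if $\mu<\delta_\beta$, and from Lemma \ref{lem:cof} if
$\mu=\delta_\beta$. Let $\beta'\leq\beta$ satisfy $\delta_{\beta'}=\mu$. There
are two cases.

\emph{Case 1: $\kappa_{\beta'}>\mu$.} This holds whenever $\beta'<\beta$,
since $\mu\in\ran(i_{\beta'\beta})$. Here $i_{\alpha\beta'}(\gamma)=\mu$, and
$\alpha$ is not a top stage. All good extenders on $\mu$ are recurrent at
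$\beta'$. Had this happened earlier, the image of $\gamma$ would have stopped
moving below $\mu$. So $\alpha,\beta'$ are as in Lemma \ref{lem:block}(i). Let
$R=N_\alpha|\gamma^{+\omega}$.

\emph{Case 2: $\beta'=\beta$ and $\kappa_\beta=\mu$.} Since $D_\beta\in X$, we
have $D_\beta=i_{\alpha\beta}(E)$ for some good $E$, not the first on
$\gamma$. Let $R=U(E)$. If $D_\beta$ is not recurrent at $\beta$, the uses of
its preimages have a bound in $X\cap\beta$. Then $\alpha,\beta$ are as in
Lemma \ref{lem:block}(ii). If it is recurrent, then $E=F_\alpha$, and by
Theorem \ref{thm:hide} the map $i_{\alpha\beta}$ has the same types as the map
in Lemma \ref{lem:block}(ii).

In both cases
\[
i_{\alpha\beta'}[R]=Y(\gamma)\cap M|\mu^{+\omega}.
\]
For $\mu<\delta_\beta$ this follows from \eqref{eq:range}. For
$\mu=\delta_\beta$ it follows from Lemma \ref{lem:hull}(2), applied to the
cofinal set $X\cap M|\mu^{+\omega}\con X\cap N_\beta$. So
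$Q|\gamma^{+\omega}=R$, the cardinal $\gamma$ is measurable in $Q$, and $j$
has the same types as $i_{\alpha\beta'}$. The regular cardinals $\geq\gamma$
of $Q$ have cofinality $\omega$, by Lemma \ref{lem:hull}(1) and because
$\alpha$ is initial. If $\xi>0$, then $\gamma>\omega_1$, and Lemma
\ref{lem:block} gives $\tp_n(j)=t_n(\gamma)^Q$.

If $\xi=0$, then $\mu=\omega_1$, and $j$ has the types of the $\omega_1$th
iterated ultrapower of $\bar P$ by its first measure. Iterate the second
measurable of the countable mouse $\bar P$ until it reaches $\omega_1$. This
fixes $t_n(\gamma)$, and in the resulting model $t_n(\gamma)$ is by definition
the type of that iterated ultrapower.
\end{proof}

\begin{theorem}\label{thm:elim}
Every suitable $P$ is club determined. There is a recursive translation of
$\LL(\aaa)$ into first-order logic under which each formula is equivalent to
its translation over every suitable $P$.
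\end{theorem}

\begin{proof}
Inside $P$, form the sweep from $0$ to $\ord$ whose steps are the blocks
$b_{\gamma_\xi}$. Every ordinal eventually stops moving. Otherwise pressing
down would give $\xi<\eta$ with $j_{\xi\eta}(\gamma_\xi)=\gamma_\eta$, which
is impossible in a sweep. So the final model $P^e$ and the map $e:P\to P^e$
are definable classes of $P$. For a first-order formula $\varphi(s,\vec t,x)$
with unary predicates $s,\vec t$, let $\varphi^e(\vec t,x)$ be the first-order
formula saying
\[
P^e\vDash\varphi(e[P],e[\vec t\,],e(x)).
\]

Fix countable sets $\vec t$ and $a\in P$. Take any $X$ as in Theorem
\ref{thm:factor} that contains them, and let $\bar t,\bar a$ be their
preimages under $\pi$. By that theorem and Lemma \ref{lem:sweep},
$P\equiv_m\bar P^e$ over $\bar P$ for every $m$. A pair of
$\equiv_0$-equivalent tuples respects the images of every subset of $\bar P$.
So the Ehrenfeucht--Fra\"iss\'e theorem gives
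\[
(P,X\cap P,\vec t,a)\equiv(\bar P^e,e[\bar P],e[\bar t\,],e(\bar a)).
\]
Thus $P\vDash\varphi(X\cap P,\vec t,a)$ iff
$\bar P\vDash\varphi^e(\bar t,\bar a)$ iff $P\vDash\varphi^e(\vec t,a)$. The
last statement does not depend on $X$, and the sets $X\cap P$ include a club.
So $\aaa s\,\varphi$ is equivalent to $\varphi^e$, and $\aaa s\,\neg\varphi$
to $\neg\varphi^e$. Now remove the quantifiers $\aaa$ from the inside out.
\end{proof}

\begin{corollary}\label{cor:upper}
Every structure in $M$ is club determined, and $C_o(\aaa)$ and $C(\aaa)$ are
definable inner models of $M$.
\end{corollary}

\begin{proof}
Relativize to a structure $\mathfrak A\in M$ inside the least suitable $P$
that contains it. This shows that $\mathfrak A$ is club determined, and that
the function sending $\mathfrak A$ to its $\LL(\aaa)$-satisfaction relation,
for parameters from $\mathfrak A$, is definable in $M$. So $M$ can carry out
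both constructions.
\end{proof}

\section{Recovering the mouse}\label{sec:lower}

We no longer assume that $N$ exists. Throughout this section $W$ is an
$\aaa$-closed inner model of $\zf$ that contains no $\omega$-strong mouse, and
all of whose structures are club determined. Let $K'$ be the core model of
$\hod^W$. By Vop\v enka's theorem every set of ordinals in $W$ is generic over
$\hod^W$. So by Fact \ref{fact:K}, every well-founded ultrapower map of $K'$
given by an ultrafilter or extender in $W$ is an iteration map.

\begin{lemma}\label{lem:Kprime}
\begin{enumerate}
\item Every infinite successor cardinal of $K'$ has cofinality $\omega$.
\item If $\s=(U,G)\in W$ is an extender structure with $U_1=K'|\mu^+$, and
$\Ult(K',G)$ is well-founded, then $\s\in K'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\cf(\delta)>\omega$, the sets $B\con\delta$ in $K'$ that satisfy
$\aaa s\,(\sup(s\cap\delta)\in B)$ form a $K'$-ultrafilter in $W$. It is
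countably complete in $V$, and its ultrapower map is discontinuous at
$\delta$. But iteration maps are continuous at successor cardinals.

(2) Let $D\in K'$ be the first extender of the iteration. The later critical
points lie above $U(D)$, so $\s=\s(D)$.
\end{proof}

\subsection{Codes}

An \emph{embedding} of an extender structure $(U,G)$ into $(U^*,G^*)$ is an
elementary $k:U\to U^*$ such that $G=k^{-1}[G^*]$ and, if $G$ is amenable,
$k(G\cap z)=G^*\cap k(z)$ for all $z\in U$. Embeddings compose. Both
conditions hold if every pair $\langle x,B\rangle\in U^*$ with $B\con U^*_0$
lies in some $k(p)$, where $p,G\cap p\in U$ and $k(G\cap p)=G^*\cap k(p)$.

\begin{lemma}\label{lem:code}
Let $\s$ be an extender structure.
\begin{enumerate}
\item If $\s$ is $\omega$-strong and embeds into $\s^*$, then $\s^*$ is
$\omega$-strong.
\item If $\s$ is not $\omega$-strong, there are $m\geq1$, a sentence $\psi$
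true in $\s$, and a formula $\varphi$ with the following properties. For any
extender structure $\T=(U,G)$ put
$A(\T)=\{x\in U_m\mid\T\vDash\varphi(x)\}$. If $\T\vDash\psi$, then:
\begin{enumerate}
\item $A(\T)\notin U$;
\item $A(\T)=k^{-1}[A(\T^*)]$ for every embedding $k:\T\to\T^*$;
\item there is an extender structure $\bar\T$ with the same $U_m$, whose
ultrapowers embed into those of $\T$, such that an inner model containing
$U_m$ contains $\bar\T$ iff it contains $A(\T)$.
\end{enumerate}
\end{enumerate}
\end{lemma}

We call $(m,\psi,\varphi)$ a \emph{code} for $\s$.

\begin{proof}
Add the definable relation ``$x\in U_r$'' to the language. For a formula
$\chi=\exists y\,\chi_0$ let $\chi^+(x,r)$ be $\exists y\in U_r\,\chi_0$. Call
a formula \emph{tame} if $G$ is amenable and $\chi^+$ defines an amenable
relation for each existential subformula $\chi$. If $\chi$ is tame in $\T$ and
$k:\T\to\T^*$ is an embedding, then
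\begin{equation}\label{eq:tame}
k(\chi^{\T}\cap U_q)=\chi^{\T^*}\cap U^*_q\quad\text{for every }q.
\end{equation}
This is proved by induction on subformulas. At an existential step,
$\chi^\T\cap U_q$ is the union of the sequence
$\langle\{x\in U_q\mid\chi^+(x,r)\}\mid r<\omega\rangle$. This sequence
belongs to $U$, and $k$ maps each of its terms correctly. Part (1) follows.

For (2), suppose first that the extender of $\s$ is not amenable. Choose $m$
so that $\s$ satisfies the sentence $\psi$ saying $G\cap U_m\notin U$. Let
$\varphi$ define $G$, and let $\bar\T$ be the extender structure of the
ultrapower by $G\cap U_m$.

Otherwise take a formula of least quantifier rank that defines a non-amenable
relation in $\s$. We may assume it has the form $\exists y\,\chi$, and then
$\chi$ is tame. Choose $m$ so that the restriction of this relation to $U_m$
is not in $U$. Let $\psi$ say this and that $\chi$ is tame. Let $\vec B$ list
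$G$ and the relations defined by the subformulas of $\chi$. Let $\varphi$
define the set $A$ of Lemma \ref{lem:subext}, and let $\bar\T$ be the collapse
given there. The missing relation is computed from $A$, which gives (a).
Equation \eqref{eq:tame} gives (b). By $\Sigma_1$-elementarity of the hull,
the collapsed relations $\vec B$ are defined in $\bar\T$ by the same formulas.
So $A(\bar\T)=A(\T)$, which completes (c).
\end{proof}

\subsection{Recognizing extenders}

In this subsection we assume the following situation.
\begin{enumerate}[label=($\star$)]
\item The map $k:K'\to K^*$ comes from a normal iteration without drops,
possibly trivial, and $K^*$ is a weasel. The sequence
$\langle S_\xi,i_{\xi\eta}\mid\xi\leq\eta\leq\beta\rangle$ is a normal
iteration of a mouse whose proper levels are small, and $\cf(\beta)>\omega$.
The ordinal $\mu=k(\mu)$ equals $i_{\xi\beta}(\kappa_\xi)$ for club many
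$\xi<\beta$. Finally, $D$ is an extender on $\mu$ in $S_\beta$ with
$U(D)=k(R)$, where $R=K'|\mu^{+\omega}$.
\end{enumerate}
We will use that
\begin{equation}\label{eq:close}
k^{-1}[B]\in K'\quad\text{for every }B\in K^*.
\end{equation}
This is clear for one internal ultrapower, and follows by induction along the
iteration.

Call $\xi<\beta$ a \emph{thread stage} if $i_{\xi\beta}$ is defined, sends
$\kappa_\xi$ to $\mu$, and sends some extender $\bar D_\xi$ to $D$. Then
$i_{\xi\beta}$ induces an embedding $\sigma_\xi:\s(\bar D_\xi)\to\s(D)$, which
agrees with it on $S_\xi|\kappa_\xi^+$. The ranges of these embeddings
increase and cover $U(D)$. For the extender actually used at $\xi$ we have
$U(D_\xi)=K^*|\kappa_\xi^{+\omega}$, and $\langle x,B\rangle\in G(D_\xi)$ iff
$x\in\sigma_\xi(B)$.

Let $X\prec H(\chi)$ be countable and contain $k\restriction R$, $D$ and the
iteration $\langle S_\xi\rangle$. Put $s=X\cap R$ and
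$\xi_0=\sup(X\cap\beta)$. Then $\xi_0$ is a thread stage,
$\kappa_{\xi_0}=\sup(s\cap\mu)$, and $k[s]\con\ran(\sigma_{\xi_0})$. By Lemma
\ref{lem:Kprime}(1), $s$ is cofinal in $R$. Since $k$ is continuous at
successor cardinals, $k[s]$ is cofinal in $k(R)$. So by Lemma
\ref{lem:hull}(2),
\begin{equation}\label{eq:tower}
\ran(\sigma_\xi)=\Hl(k[s],\kappa_\xi)
\quad\text{for all thread stages }\xi\geq\xi_0.
\end{equation}

Call $\gamma<\mu$ \emph{$s$-closed} if $\Hl(s,\gamma)\cap\mu=\gamma$. In this
case let $\pi_\gamma:R^\gamma\to R$ invert the collapse of $\Hl(s,\gamma)$.
Call $\gamma$ \emph{$l$-coherent} if moreover $R^\gamma|\gamma^{+l}$ and
$K'|\gamma^{+l}$ have the same elements. For $1$-coherent $\gamma$ let
$\s_\gamma=\s(\pi_\gamma\restriction K'|\gamma^+)$. Its universe is
$K'|\gamma^{+\omega}$.

\begin{lemma}\label{lem:tower}
\begin{enumerate}
\item If $\gamma$ is $s$-closed, then $k(\gamma)=\kappa_\xi$ for a thread
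stage $\xi\geq\xi_0$.
\item If in addition $\gamma$ is $l$-coherent, $l\geq1$, then
$U(\bar D_\xi)_l$ and $U(D_\xi)_l$ have the same elements,
$\sigma_\xi\circ k=k\circ\pi_\gamma$ on $K'|\gamma^{+l}$, and $k$ embeds
$\s_\gamma$ into $\s(D_\xi)$.
\item If $\xi\geq\xi_0$ is a thread stage and $\gamma=\kappa_\xi=k(\gamma)$,
then $\gamma$ is $1$-coherent. If also $D_\xi=\bar D_\xi$, then $\gamma$ is
$l$-coherent for every $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Applying $k$ to each function in $s$ gives
$\Hl(k[s],k(\gamma))\cap\mu=k(\gamma)$. Let $\xi\geq\xi_0$ be least with
$k(\gamma)<\nu_\xi$. An ordinal of $\ran(i_{\xi\beta})$ below $\mu$ has the
form $\sigma_{\xi_0}(f)(a)$ with $a\in\fin{k(\gamma)}$, so by \eqref{eq:tower}
it is below $k(\gamma)$. Hence $i_{\xi\beta}(\kappa_\xi)=\mu$ and
$\kappa_\xi\leq k(\gamma)<\nu_\xi$. Since $k(\gamma)$ is a limit cardinal of
$K^*$ and $\nu_\xi\leq(\kappa_\xi^{+\omega})^{K^*}$, we get
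$k(\gamma)=\kappa_\xi$.

(2) Write $\pi=\pi_\gamma$ and $\bar s=\pi^{-1}[s\cap R_l]$. This set is
cofinal in $K'|\gamma^{+l}$, so
$\Hl(k[\bar s],\kappa_\xi)=k(K'|\gamma^{+l})=U(D_\xi)_l$. For $f,g\in\bar s$,
the model $K'$ satisfies
\[
\forall a,b\in\fin\gamma\
\big(f(a)\in g(b)\leftrightarrow\pi(f)(a)\in\pi(g)(b)\big),
\]
and likewise for equality. Applying $k$, we see that
$k(f)(a)\mapsto k(\pi(f))(a)$, for $a\in\fin{\kappa_\xi}$, is an
$\in$-isomorphism of $U(D_\xi)_l$ onto $\ran(\sigma_\xi)\cap k(R_l)$. It is
therefore a restriction of $\sigma_\xi$. This proves the first two assertions.

Let $z\in K'|\gamma^{+\omega}$, and let $f\in\bar s$ map $\fin\gamma$ to
subsets of $K'|\gamma$. The extender of $\s_\gamma$ meets $p=z\times\ran(f)$
in
\[
\{\langle x,f(a)\rangle\mid a\in\fin\gamma,\ x\in z\cap\pi(f)(a)\}.
\]
This set belongs to $K'$, and $k$ sends it to $G(D_\xi)\cap k(p)$. The sets
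$k(p)$ cover all the relevant pairs, so $k$ is an embedding.

(3) By \eqref{eq:tower}, $k$ maps $\Hl(s,\gamma)$ into $\ran(\sigma_\xi)$. So
$\gamma$ is $s$-closed, and trivially $0$-coherent. Suppose that $\gamma$ is
$l$-coherent and $U(\bar D_\xi)_{l+1}=U(D_\xi)_{l+1}$; the latter always holds
for $l=0$. Put $H=K'|\gamma^{+l}$, so that $\sigma_\xi\circ k=k\circ\pi_\gamma$
on $H$. It suffices to show that $R^\gamma$ and $K'$ have the same subsets of
$H$.

If $b\con R_l$ lies in $\Hl(s,\gamma)$, then
$\sigma_\xi^{-1}(k(b))\in K^*$. So
$\pi_\gamma^{-1}[b]=k^{-1}[\sigma_\xi^{-1}(k(b))]$ belongs to $K'$ by
\eqref{eq:close}.

Conversely, let $\bar b\con H$ lie in $K'$. Write
$\sigma_\xi(k(\bar b))=k(f)(a)$ with $f\in s$, $a\in\fin\eta$ and
$\eta<\gamma$. The ultrafilter $\mathcal U$ of those $Z\con\fin\eta$ in $K'$
with $a\in k(Z)$ belongs to $K'|\gamma$ by \eqref{eq:close}. Hence
\[
b=k^{-1}[k(f)(a)]
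=\big\{x\in R_l\mid\{u\in\fin\eta\mid x\in f(u)\}\in\mathcal U\big\}
\]
belongs to $\Hl(s,\gamma)$, and $\pi_\gamma^{-1}[b]=\bar b$.
\end{proof}

If $E$ is an extender with $U(E)=k(K'|\gamma^{+\omega})$, write $k^{-1}\s(E)$
for $(K'|\gamma^{+\omega},k^{-1}[G(E)])$.

\begin{lemma}\label{lem:recognize}
Under $(\star)$, the following cannot both hold.
\begin{enumerate}
\item $\s=k^{-1}\s(D)$ is an extender structure with a code
$(m,\psi,\varphi)$, and $k$ embeds it into $\s(D)$.
\item For unboundedly many $\xi<\beta$ we have $i_{\xi\beta}(D_\xi)=D$,
$k(\kappa_\xi)=\kappa_\xi$ and $k^{-1}\s(D_\xi)\vDash\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume both. By Lemma \ref{lem:code} and acceptability, $A(\s)\notin K'$. We
will define this set in stationary logic. Let $\Phi(s,\gamma)$ say that
$\gamma$ is $s$-closed and $(m+1)$-coherent, and that $\s_\gamma\vDash\psi$.

The formula $\Phi$, and the restriction of $\pi_\gamma$ to $K'|\gamma^{+m+1}$,
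are first-order definable over $(R,s)$. Indeed, membership in $\Hl(s,\gamma)$
is definable. Suppose that $\gamma$ is $l$-coherent and that $\pi_\gamma$ has
been defined on $K'|\gamma^{+l}$. The subsets of $K'|\gamma^{+l}$ in
$R^\gamma$ are the preimages of the subsets of $R_l$ in the hull. This
expresses $(l+1)$-coherence and defines $\pi_\gamma$ on these subsets, which
code all elements of $K'|\gamma^{+l+1}$.

Let $s=X\cap R$ be as above. By assumption (2) and Lemma \ref{lem:tower}, some
$\gamma$ satisfies $\Phi(s,\gamma)$.

\begin{claim}
If $\Phi(s,\gamma)$ holds, then $A(\s_\gamma)=\pi_\gamma^{-1}[A(\s)]$.
\end{claim}

\begin{proof}
Let $k(\gamma)=\kappa_\xi$. The extenders $D_\xi$ and $\bar D_\xi$ are both on
$\kappa_\xi$ in $S_\xi$, and by Lemma \ref{lem:tower}(2) their ultrapowers
have the same subsets of $K^*|\kappa_\xi^{+m}$. We show that they are equal.

Suppose $D_\xi$ comes first. Then $A(\s(D_\xi))$ belongs to the ultrapower by
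$\bar D_\xi$, hence to $U(D_\xi)\con K^*$. By \eqref{eq:close} its preimage
$A(\s_\gamma)$ belongs to $K'$. This contradicts $\s_\gamma\vDash\psi$.

Suppose $\bar D_\xi$ comes first. In the same way
$A(\s(\bar D_\xi))\in U(\bar D_\xi)$. This is a first-order property of a
proper level of $S_\xi$, so $A(\s(D))\in U(D)\con K^*$. By \eqref{eq:close},
$A(\s)\in K'$, again a contradiction.

So $\sigma_\xi\circ k$ embeds $\s_\gamma$ into $\s(D)$. It agrees with
$k\circ\pi_\gamma$ on $K'|\gamma^{+m}$, and Lemma \ref{lem:code} gives
\[
A(\s_\gamma)=\pi_\gamma^{-1}\big[k^{-1}[A(\s(D))]\big]
=\pi_\gamma^{-1}[A(\s)].\qedhere
\]
\end{proof}

Any given $x\in R$ belongs to almost every $s$. Therefore
\[
A(\s)=\big\{x\in R_m\mid R\vDash\aaa s\,\exists\gamma\,
\big(\Phi(s,\gamma)\land x\in\pi_\gamma[A(\s_\gamma)]\big)\big\}\in W.
\]
So $W$ contains the structure $\bar\s$ of Lemma \ref{lem:code}. The ultrapower
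of $K'$ by $\bar\s$ embeds into the one by $\s$, which embeds into
$\Ult(K^*,D)$. The latter is well-founded because $D$ is recurrent. By Lemma
\ref{lem:Kprime}(2), $\bar\s\in K'$. Hence $A(\s)\in K'$, a contradiction.
\end{proof}

\subsection{Universality and the main theorems}

\begin{theorem}\label{thm:universal}
No small mouse iterates past $K'$.
\end{theorem}

\begin{proof}
Suppose one does, and let $\langle S_\xi,i_{\xi\eta}\rangle$ and
$\langle K_\xi,k_{\xi\eta}\rangle$ be the two sides of the coiteration. By the
proof of the comparison lemma, the second side does not drop and its direct
limit is a weasel $K^*$, with map $k$. Moreover there is a club class $\Gamma$
of stages, beyond all drops, such that for $\gamma<\mu$ in $\Gamma$,
\[
\kappa_\gamma=\gamma,\qquad i_{\gamma\mu}(\gamma)=\mu,\qquad
k[\gamma]\con\gamma.
\]
For $\gamma\in\Gamma$ the models $S_\gamma$ and $K_\gamma$ have the same
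subsets of $\gamma$. So $\gamma$ is regular in $K_\gamma$, hence in $K'$, and
$k_{0\gamma}(\gamma)=\gamma$.

\begin{claim}
Only countably many $\gamma\in\Gamma$ are moved by $k$.
\end{claim}

\begin{proof}
It suffices to bound them below any given $\mu\in\Gamma$ of cofinality
$\omega_1$. Let $s\prec K'|\mu^+$ be countable and cofinal. For all large
$\gamma\in\Gamma\cap\mu$ we have $k_{0\mu}[s]\con\ran(i_{\gamma\mu})$. Let
$B\con\gamma$ lie in $S_\gamma$. By Lemma \ref{lem:hull}(2),
$i_{\gamma\mu}(B)=k_{0\mu}(f)(a)$ with $f\in s$ and $a\in\fin\gamma$. Thus
$i_{\gamma\mu}(B)=k_{\gamma\mu}(B')$, where $B'=k_{0\gamma}(f)(a)$ and
$B'\cap\gamma=B$. It follows that
\[
k_{\gamma\mu}(B)=i_{\gamma\mu}(B)\cap k_{\gamma\mu}(\gamma).
\]
If $k$ moved $\gamma$, the two sides would therefore use the same extender at
stage $\gamma$, which is impossible.
\end{proof}

Discard an initial segment of $\Gamma$, so that $k$ fixes all its points. Now
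$(\star)$ holds at every limit point $\mu$ of $\Gamma$ of cofinality
$\omega_1$, with $\beta=\mu$ and $D=D_\mu$. By Lemma \ref{lem:tower}(2,3), for
all large $\gamma\in\Gamma\cap\mu$ the structure $k^{-1}\s(D_\gamma)$ is an
extender structure that $k$ embeds into $\s(D_\gamma)$. So this too fails at
only countably many points, and we may assume that it holds throughout
$\Gamma$. By Lemmas \ref{lem:small}(1) and \ref{lem:code}, each
$k^{-1}\s(D_\gamma)$ has a code.

To each limit point $\gamma$ of $\Gamma$ of cofinality $\omega_1$ assign the
least such code, the first $\xi\in\Gamma$ at which $D_\gamma$ has a preimage,
and the index of that preimage. On a club class this value is coded by an
ordinal below $\gamma$. For each value, take the limit points of its fiber if
the fiber is unbounded, and a final segment disjoint from the fiber otherwise.
The diagonal intersection of these clubs gives a point $\mu$ of cofinality
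$\omega_1$ that is a limit of points with the same value as $\mu$. This
contradicts Lemma \ref{lem:recognize}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If $N$ exists, Club Determinacy holds by Corollary \ref{cor:upper}.
Conversely, assume Club Determinacy and suppose that $N$ does not exist. Then
all mice are small, $\pistol$ does not exist, and $W=C(\aaa)$ satisfies the
assumptions of this section. By Theorem \ref{thm:universal} and Fact
\ref{fact:K}, there is an iteration map $j:K\to K'$. Let $\lambda$ be a
singular cardinal. Then $\lambda^+$ is a successor cardinal of $K$, so $j$ is
continuous at it. Thus $j(\lambda^+)$ is a successor cardinal of $K'$ of
uncountable cofinality, contradicting Lemma \ref{lem:Kprime}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $W$ be $C_o(\aaa)$ or $C(\aaa)$. By Corollary \ref{cor:upper}, $W\con M$,
the assumptions of this section hold, and $K'$ is definable in $M$. All mice
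in $M$ are small. By Theorem \ref{thm:universal} and Fact \ref{fact:K} applied
in $M$, the weasel $K'$ is a normal iterate of $M$ without drops.

Suppose this iteration is nontrivial. Let $D$ be its first extender and
$\mu=\crit(D)$, so that $U(D)=K'|\mu^{+\omega}$. Take $\beta$ with
$\delta_\beta=\mu$ from Lemma \ref{lem:cof}. The successor cardinals of $U(D)$
have cofinality $\omega$, while the measurables $\leq\mu$ of $N_\beta$ have
uncountable cofinality. So $D$ is good in $N_\beta$, and hence recurrent at
$\beta$. Thus $(\star)$ holds for the canonical iteration, with $k$ the
identity. The structure $\s(D)$ has a code by Lemma \ref{lem:small}(1), and it
is elementarily equivalent to $\s(D_\xi)$ whenever $i_{\xi\beta}(D_\xi)=D$.
This contradicts Lemma \ref{lem:recognize}. Therefore $M=K'\con W$, and $W=M$.

Items (1) and (2) were proved for $M$ in section \ref{sec:mouse}. For (3), let
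$\vartheta\geq\omega_2$ be regular. By Lemma \ref{lem:Fstages},
$M|\vartheta^{+\omega}$ is $N_\vartheta$ without its top extender. By (M1) and
(M2), for $n\geq1$ the extender indexed at $(\vartheta^{+n})^M$ witnesses in
$M$ that $\vartheta$ is $(\vartheta+n)$-strong. The second half of (3) follows
from Proposition \ref{prop:exists}, since $M$ contains no $\omega$-strong
mouse. For (4), the theory of $M$ is the theory of $N|\crit(F)$, wherever the
iteration is performed.
\end{proof}

\section{Open questions}

Ya'ar \cite{Yaar} asked whether a proper class of Woodin cardinals determines
the length of the sequence of iterated $C(\aaa)$s. By Theorem \ref{thm:B},
every first-order assertion about the iterates from $C(\aaa)$ onwards is
decided by $N$. We have not computed the answer. Club Determinacy fails inside
$C(\aaa)$ by Theorem \ref{thm:A}, so the analysis above does not apply a
second time.

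\begin{question}
If $N$ exists, does $C(\aaa)$ satisfy $V=C(\aaa)$?
\end{question}

In section \ref{sec:lower}, Club Determinacy was used only to make the
successor cardinals of $K'$ have countable cofinality. This suggests the
following.

\begin{question}
If $N$ does not exist, must the core model of $C(\aaa)$ be universal?
\end{question}

Finally, a universe in which the two definitions of the model differ cannot
contain $N$, and so it has a small core model.

\begin{question}
Does $\zfc$ prove that $C_o(\aaa)=C(\aaa)$?
\end{question}

\end{document}
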